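\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\newcommand{\FF}{\mathbf{F}}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{quest}[thm]{\bf Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\bf Definition}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}
\newtheorem{notation}[thm]{\bf Notation}

\title{Oscillating {B}etti numbers over {K}oszul algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a local ring or a standard graded algebra, and $M$ a finitely generated $R$-module. Ramras asked whether the Betti numbers of $M$ are eventually constant unless they tend to infinity, and Avramov asked whether they are always eventually nondecreasing. We answer both questions in the negative, already for linear resolutions over Koszul algebras. Over every field we construct such a resolution with Betti numbers $5,5,6,5,5,6,\dots$, and others, of polynomial and of exponential growth, whose Betti numbers decrease infinitely often. We also determine, up to an additive constant, all periodic Betti sequences over local rings, and we realize them over Artinian Gorenstein rings.
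\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative Noetherian local ring with residue field $K$, or a standard graded $K$-algebra, and let $M$ be a finitely generated (graded) $R$-module. The \emph{Betti number} $\beta_i(M)=\dim_K\Tor_i^R(M,K)$ is the rank of the $i$-th module in the minimal free resolution of $M$. We write $\Omega^iM$ for the $i$-th syzygy module. The \emph{complexity} of $M$ is the least integer $d\geq0$ with $\beta_i(M)=O(i^{d-1})$, and it is $\infty$ if there is no such integer.

A graded resolution is \emph{linear} if its $i$-th module is generated in degree $i$ for all $i$. The algebra $R$ is \emph{Koszul} if $K$ has such a resolution \cite{Priddy}. This is the case when $R$ is \emph{G-quadratic}, that is, when its defining ideal has a Gr\"obner basis of quadrics; see the survey \cite{CNR}.

Avramov and Eisenbud \cite{AE} proved that finitely generated modules over a Koszul algebra have finite regularity, as they do over a polynomial ring. This analogy is one reason for the interest in Koszul algebras. Conca, Herzog, Trung and Valla \cite{CHTV} showed that large diagonal subalgebras of bigraded algebras are Koszul, and Kumar \cite{Kumar}, guided by the analogy, carried their results from polynomial rings to Koszul base rings. These results control the degrees of syzygies. In this article we study the ranks of the free modules, and we find that the Koszul property does not make them regular.

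\medskip

Two questions on these ranks have been asked for arbitrary local rings. Ramras \cite{Ramras} asked in 1980 whether the sequence $\beta_i(M)$ is either eventually constant or tends to infinity. Avramov \cite{Av84} asked in 1984 whether it is always eventually nondecreasing. See \cite[Section 4.3]{Av98} and \cite{MP} for surveys. Eisenbud \cite{Eis} proved that a bounded Betti sequence over a complete intersection is eventually constant. Both questions have positive answers for modules of finite complete intersection dimension \cite{AGP}, for rings with $\mathfrak m^3=0$ \cite{Le85}, for Golod rings \cite{Le90,Peeva}, and for Cohen--Macaulay rings of small multiplicity \cite{GP}. Gasharov and Peeva \cite{GP} constructed periodic resolutions of arbitrary period, as well as bounded resolutions which are not periodic, but their examples have constant Betti numbers. To our knowledge no counterexample to either question was known.

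\medskip

We prove the following:
\begin{itemize}
\item[(i)] Over every field there are a Koszul algebra and a module with a linear resolution whose Betti numbers are $5,5,6,5,5,6,\dots$. More generally, every integer sequence of odd period is the Betti sequence of such a module, after a suitable constant is added.
\item[(ii)] Over every field, and for every $d\in\{1,2,\dots,\infty\}$, there are a Koszul algebra and a module $M$ of complexity $d$ with a linear resolution such that $\beta_{i+1}(M)<\beta_i(M)$ for infinitely many $i$.
\item[(iii)] An integer sequence $(a_i)$ of period $m$ differs by a constant from the Betti sequence of a module over a local ring if and only if $\sum_{i=0}^{2m-1}(-1)^ia_i=0$. The ring can then be chosen Artinian and Gorenstein.
\end{itemize}

\medskip

In Section 2 we show how to make a complex exact by changing the ring. We add socle elements and alter the multiplication so that the new connecting homomorphisms are bijective. Proposition \ref{closing} says that, for a complex with independent entries, this comes down to an equality of dimensions.

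In Section 3 we arrange this equality, starting from a sum of shifted Koszul complexes and a trivial extension of a polynomial ring. This gives (i) and (ii); see Theorem \ref{koszul-thm}, Example \ref{556} and Corollary \ref{cx}.

In Section 4 we replace the polynomial ring by a tensor product of rings with $\mathfrak m^2=0$ and obtain (iii); see Theorem \ref{gor-thm}. We then return briefly to diagonal subalgebras.

\section{Generalities and preliminary results}

Let $A$ be a standard graded $K$-algebra and $A_+=A_{\geq1}$. For an $A$-module $E$, the \emph{trivial extension} $A\ltimes E$ is the ring $A\oplus E$ in which $E$ is an ideal of square zero.

\begin{notation}
Fix integers $m\geq3$ and $\kappa\geq1$. A sequence $a=(a_i)_{i\in\mathbb Z}$ of rational numbers has \emph{type $(m,\kappa)$} if $a_{i+m}=\kappa a_i$ for all $i$. Laurent polynomials in $t$ act on such sequences by $(ta)_i=a_{i-1}$, and $\kappa t^m$ acts as the identity. Values $\kappa>1$ are needed only for Example \ref{expo}.

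An $m$-periodic sequence $a$ is \emph{balanced} if $\sum_{i=0}^{2m-1}(-1)^ia_i=0$. This does not depend on the choice of the period. It holds for constant sequences and for all sequences of odd period. Set
\[
q(t)=\begin{cases} t^m-1 &\text{if $m$ is odd,}\\ (t^m-1)/(t+1) &\text{if $m$ is even,}\end{cases}
\qquad \nu(t)=1+t+\dots+t^{m-1}.
\]
Then $a$ is balanced if and only if $qa=0$. The sequence $\nu a$ is always constant.
\end{notation}

The following restriction comes from a familiar length count.

\begin{lem}\label{necessary}
If the Betti numbers of a module $M$ eventually agree with a periodic sequence, then that sequence is balanced.
\end{lem}

\begin{proof}
Let $\mathfrak p$ be a minimal prime of $R$. Let $\ell$ and $r_i$ be the lengths of $R_{\mathfrak p}$ and $(\Omega^iM)_{\mathfrak p}$. Then $\ell\beta_i(M)=r_i+r_{i+1}$. Hence the $r_i$ are bounded, and so are the partial sums of $\sum(-1)^i\beta_i(M)$.
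\end{proof}

\begin{defn}
A \emph{linear complex of type $(m,\kappa)$} over $A$ is a complex
\[
\FF:\quad\cdots\longrightarrow N_2\otimes A\xrightarrow{\ D_2\ }N_1\otimes A\xrightarrow{\ D_1\ }N_0\otimes A,
\]
where the $N_i$ are finite dimensional vector spaces with fixed bases, the $D_i$ are matrices with entries in $A_1$, and $N_{i+m}=N_i^{\oplus\kappa}$, $D_{i+m}=D_i^{\oplus\kappa}$. Its \emph{rank sequence} is the sequence $b$ of type $(m,\kappa)$ with $b_i=\dim N_i$ for $i\geq0$. We write
\[
v(b)=b_0b_1+b_1b_2+\dots+b_{m-1}b_m
\]
for the total number of entries of $D_1,\dots,D_m$.
\end{defn}

Homology will be considered only in degrees $i\geq1$, and \emph{acyclic} means that it vanishes there. For a graded $A$-module $E$, the differential of $\FF\otimes E$ maps $N_i\otimes E_j$ to $N_{i-1}\otimes E_{j+1}$. Hence $H_i(\FF\otimes E)$ is graded by $j$, which we call the \emph{level}. If $\kappa=1$, then $\FF$ extends periodically to all $i\in\mathbb Z$, and the transposed matrices form another complex $\FF^*$ of type $(m,1)$.

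We first examine the generic complex. For $\kappa=1$, the ring $B$ below is the coordinate ring of the scheme of circular complexes, which for two matrices was studied by Strickland \cite{St}.

\begin{lem}\label{generic}{\rm (Technical Lemma)}
Let $b$ be a sequence of type $(m,\kappa)$ such that $b_i$ is an integer $\geq2$ for all $i\geq0$. For $1\le i\le m$ let $X_i$ be a $b_{i-1}\times b_i$ matrix, all the entries being distinct variables, and set $X_{m+1}=X_1^{\oplus\kappa}$. Let $B$ be the quotient of $K[X_1,\dots,X_m]$ by the entries of $X_1X_2,\dots,X_mX_{m+1}$. If $1\leq i\leq m$ and $\xi$ is a column of linear forms with $X_i\xi=0$ in $B$, then $\xi=X_{i+1}\eta$ for a column $\eta$ of scalars.
\end{lem}

\begin{proof}
Since $m\geq3$, no monomial occurs in two of the defining quadrics of $B$. Fix a row index $\alpha$, and let $V_\alpha$ be the span of the variables in row $\alpha$ of $X_i$. The quadric $(X_i\xi)_\alpha$ is a linear combination of defining quadrics, and each of its monomials contains a variable from $V_\alpha$. So the same holds for each defining quadric that occurs in the combination. As $X_i$ has at least two rows, only the entries in row $\alpha$ of $X_iX_{i+1}$ have this property.

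Thus there is a column $\eta_\alpha$ of scalars such that $\xi_\alpha=\xi-X_{i+1}\eta_\alpha$ satisfies $(X_i\xi_\alpha)_\alpha=0$ in the polynomial ring. Being a linear syzygy on the variables of row $\alpha$, the column $\xi_\alpha$ has its entries in $V_\alpha$. Now $\xi_1-\xi_2=X_{i+1}(\eta_2-\eta_1)$, and the variables in $V_1$, in $V_2$ and in $X_{i+1}$ are distinct. Hence $\xi_1=0$.
\end{proof}

\begin{defn}
Let $T\subseteq A_{\geq2}$ be a graded subspace with $A_+T=0$. Let $W$ be a finite dimensional vector space and $\varphi:\Sym^2A_1\to T\oplus W$ a linear map. Define a $K$-algebra $A_\varphi=K\oplus A_+\oplus W$ by
\[
(f+s)*(f'+s')=ff'+\varphi(f_1\cdot f_1')\qquad (f,f'\in A_+,\ \ s,s'\in W).
\]
Here $f_1$ is the component of degree one, and the dot denotes the product in $\Sym A_1$.
\end{defn}

Such a product has no component of degree one. So both ways of multiplying three elements of $A_+\oplus W$ give $ff'f''$, and $A_\varphi$ is commutative and associative. The subspace $T\oplus W$ is an ideal killed by $A_+\oplus W$, and the quotient by it is $A/T$. If $T=0$, then $A_\varphi$ is graded, with $W$ in degree two. If $A$ is Artinian, then $A_\varphi$ is Artinian and local.

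All our examples are obtained from the next proposition.

\begin{prop}\label{closing}
Let $A$ and $T$ be as above. Let $\FF$ be a linear complex of type $(m,\kappa)$ over $A$ with ranks $b_i\geq2$, and let $w\geq\dim T+\binom{v(b)+1}{2}$ be an integer. Assume that:
\begin{enumerate}
\item[(a)] the $v(b)$ entries of $D_1,\dots,D_m$ are linearly independent;
\item[(b)] for $i\geq1$, every cycle in $N_i\otimes A_{\geq2}$ is the sum of a boundary and an element of $N_i\otimes T$;
\item[(c)] $\dim H_i(\FF\otimes A/T)=w\,b_{i-1}$ for $i\geq1$.
\end{enumerate}
Write $A_1=V\oplus U$, where $V$ is the span of the entries, and let $\dim W=w-\dim T$. Then every linear map $\Sym^2U\to T\oplus W$ extends to a map $\varphi$ such that the matrices $D_i$ form an acyclic complex over $A_\varphi$.

If moreover $\kappa=1$, the field $K$ is infinite, and $\FF^*$ satisfies {\rm(b)} and {\rm(c)} for its own rank sequence and the same $T$ and $w$, then one $\varphi$ can be chosen for both $\FF$ and $\FF^*$.
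\end{prop}

\begin{proof}
We have $\Sym^2A_1=\Sym^2V\oplus(V\otimes U)\oplus\Sym^2U$. By (a) we may identify $\Sym V$ with the polynomial ring of Lemma \ref{generic}, so that $D_i$ corresponds to $X_i$. Since $\dim B_2\leq\dim W$, we can define $\varphi$ on $\Sym^2V$ as a composite
\[
\Sym^2V\twoheadrightarrow B_2\hookrightarrow W.
\]
Then $D_i*D_{i+1}=0$, so the $D_i$ form a complex over $A_\varphi$. It remains to choose the restriction $\psi$ of $\varphi$ to $V\otimes U$.

The differential vanishes on $N_i\otimes(T\oplus W)$. Hence the exact sequence
\[
0\longrightarrow T\oplus W\longrightarrow A_\varphi\longrightarrow A/T\longrightarrow0
\]
gives connecting homomorphisms
\[
\delta_i:H_i(\FF\otimes A/T)\longrightarrow N_{i-1}\otimes(T\oplus W),
\]
and the complex over $A_\varphi$ is acyclic if they are all bijective. As $\delta_{i+m}=\delta_i^{\oplus\kappa}$, we need only consider $1\le i\le m$.

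Represent a class in $H_i(\FF\otimes A/T)$ by $\xi\in N_i\otimes A$ with $D_i\xi\in N_{i-1}\otimes T$. By (a), the component of $\xi$ in $N_i\otimes A_0$ is zero. Write its component in $N_i\otimes A_1$ as $\xi_V+\xi_U$. Boundaries have $\xi_U=0$, so $\pi_i[\xi]=\xi_U$ defines a linear map on homology. By the definition of the product,
\begin{equation}\label{delta}
\delta_i=\delta_i^0+\Psi_i\pi_i,\qquad\text{where}\quad
\delta_i^0[\xi]=D_i\xi+\varphi(D_i\cdot\xi_V),\quad
\Psi_i(\theta)=\psi(D_i\cdot\theta).
\end{equation}

We claim that $\delta_i^0$ is injective on $\ker\pi_i$. Assume $\xi_U=0$ and $\delta_i^0[\xi]=0$. The two terms of $\delta_i^0[\xi]$ lie in $N_{i-1}\otimes T$ and in $N_{i-1}\otimes W$, so both vanish. The vanishing of the second and Lemma \ref{generic} give $\xi_V=D_{i+1}\eta$ with $\eta\in N_{i+1}$. The vanishing of the first shows that $\xi-D_{i+1}\eta$ is a cycle in $N_i\otimes A_{\geq2}$. By (b) we get $[\xi]=0$, as claimed.

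By (c), the source and the target of $\delta_i^0$ have the same dimension. So the restriction of $\delta_i^0$ to $\ker\pi_i$ extends to an isomorphism, which differs from $\delta_i^0$ by a map factoring through $\pi_i$. In other words, $\delta_i^0+\Theta_i\pi_i$ is bijective for some linear map
\[
\Theta_i:N_i\otimes U\longrightarrow N_{i-1}\otimes(T\oplus W).
\]
View $\Theta_i$ as a $b_{i-1}\times b_i$ matrix of linear maps $U\to T\oplus W$. The entries of $D_1,\dots,D_m$ form a basis of $V$, so we may define
\[
\psi\big((D_i)_{\alpha\beta}\cdot f\big)=(\Theta_i)_{\alpha\beta}(f)\qquad(f\in U,\ 1\le i\le m).
\]
Then $\Psi_i=\Theta_i$, and all the $\delta_i$ are bijective by \eqref{delta}.

For the last assertion, note that the same map on $\Sym^2V$ serves for $\FF^*$, since transposing does not change the set of entries of the products. For each of the two complexes, the bijectivity of the connecting homomorphisms is a nonempty Zariski open condition on $\psi$. Over an infinite field the two open sets meet.
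\end{proof}

To meet condition (c) we have to solve linear equations in nonnegative integers. We use a classical theorem of Poincar\'e and P\'olya \cite[Theorem 56]{HLP}: if a real polynomial $g(x)$ is positive on $[0,\infty)$, then for $r\gg0$ all coefficients of $(1+x)^rg(x)$, up to its degree, are positive.

\begin{lem}\label{positive}
Let $x=1+t$ or $x=2-t$. There are an integer $d\geq m$ and a number $\varepsilon>0$ with the following property. If $f\in\mathbb Q[t]/(q)$ satisfies $|f(\zeta)|<\varepsilon f(1)$ for all complex roots $\zeta\neq1$ of $q$, then $f=p_0+p_1x+\dots+p_dx^d$ with positive rational numbers $p_j$.
\end{lem}

\begin{proof}
The polynomial $q/(t-1)$ is positive on the real line. So it has a multiple $g$ of some degree $d\geq m$ whose coefficients with respect to $1,x,\dots,x^d$ are positive and rational. Scale $g$ so that it takes the value $1$ at $t=1$. Then $f/f(1)-g$ vanishes at $t=1$ and has absolute value less than $\varepsilon$ at the other roots of $q$. These roots are simple. By interpolation, $f/f(1)-g$ is congruent modulo $q$ to a polynomial in $x$ of degree less than $m$ whose coefficients are $O(\varepsilon)$. For small $\varepsilon$, adding this polynomial to $g$ leaves all coefficients positive.
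\end{proof}

\section{Linear resolutions over Koszul algebras}

In this section $K$ is an arbitrary field and $u=1+t$. Our aim is the following theorem.

\begin{thm}\label{koszul-thm}
Let $m\geq3$ and let $a$ be a balanced $m$-periodic sequence of integers. There are integers $\lambda\geq1$ and $\mu$, a G-quadratic $K$-algebra $R$, and an $R$-module $M$ with a linear resolution, such that $\Omega^mM\cong M(-m)$ and
\[
\beta_i(M)=\lambda a_i+\mu\qquad\text{for all } i\geq0.
\]
If $m$ is odd, one can take $\lambda=1$.
\end{thm}

The next proposition reduces the theorem to a numerical identity.

\begin{prop}\label{criterion}
Let $n\geq1$, and let $c$ be a sequence of type $(m,\kappa)$ such that $c_j$ is a nonnegative integer for $j\geq-n$. Set $b=u^nc$ and assume $b_i\geq2$ for $i\geq0$. Let $e_0,\dots,e_n,w$ be nonnegative integers with
\begin{equation}\label{identity}
(e_0+e_1u+\dots+e_nu^n-t^{-1})\,c=w\,tb,
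\end{equation}
\begin{equation}\label{size}
w\geq\binom{v(b)+1}{2},\qquad e_n\geq v(b)+2\lceil\sqrt w\,\rceil .
\end{equation}
Then there are a G-quadratic $K$-algebra $R$ and an $R$-module $M$ with a linear resolution, such that $\beta_i(M)=b_i$ for all $i\geq0$ and $\Omega^mM\cong M(-m)^{\oplus\kappa}$.
\end{prop}

\begin{proof}
{\bf Step 1: the complex.} Let $S=K[x_1,\dots,x_n]$ and $Q_j=S/(x_1,\dots,x_j)$, so that $Q_0=S$ and $Q_n=K$. For $j\geq-n$ choose vector spaces $C_j$ of dimension $c_j$ with $C_{j+m}=C_j^{\oplus\kappa}$. Set
\[
N_i=\bigoplus_{l=0}^n\ {\textstyle\bigwedge^l}K^n\otimes C_{i-l},
\]
and let $\partial_i$ be induced by the Koszul differential on $x_1,\dots,x_n$. This is a linear complex $\mathbf G$ of type $(m,\kappa)$ over $S$ with rank sequence $b$. The $l$-th Koszul homology of $Q_j$ is $\bigwedge^lK^j$, represented by cycles with constant coefficients. Therefore
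\begin{equation}\label{koszul-homology}
H_i(\mathbf G\otimes Q_j)\ \text{ lies in level $0$ and has dimension }(u^jc)_i.
\end{equation}

Consider the standard graded algebra
\[
A=S\ltimes E,\qquad E=\bigoplus_{j=0}^nQ_j(-1)^{e_j}.
\]
The generators of the summand $K(-1)^{e_n}$ are killed by $A_+$. Use $v(b)$ of them as the entries of matrices $X_1,\dots,X_m$, where $X_i$ has size $b_{i-1}\times b_i$. Put $X_{i+m}=X_i^{\oplus\kappa}$ and $D_i=\partial_i+X_i$. These matrices form a linear complex $\FF$ over $A$ which satisfies condition (a) of Proposition \ref{closing}.

There is an exact sequence of complexes
\[
0\longrightarrow\mathbf G\otimes E\longrightarrow\FF\longrightarrow\mathbf G\longrightarrow0.
\]
By (a), $\FF$ has no homology in level $0$, while all the homology of $\mathbf G$ lies there. So the maps $H_i(\FF)\to H_i(\mathbf G)$ vanish, and we obtain exact sequences
\[
0\longrightarrow H_{i+1}(\mathbf G)\longrightarrow H_i(\mathbf G\otimes E)\longrightarrow H_i(\FF)\longrightarrow0.
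\]
By \eqref{koszul-homology} and \eqref{identity}, the space $H_i(\FF)$ lies in level $1$ and has dimension
\[
\sum_{j=0}^ne_j(u^jc)_i-c_{i+1}=w\,b_{i-1}.
\]
Thus conditions (b) and (c) hold with $T=0$.

\smallskip
{\bf Step 2: the ring.} Write $A=P/J$, where $P$ is the polynomial ring on $x_1,\dots,x_n$ and the generators of the cyclic summands of $E$. The ideal $J$ is generated by quadratic monomials. Let $U$ be the span of the variables of $P$ which are not entries of the $X_i$. It is a complement to the span $V$ of the entries of the $D_i$.

Put $s=\lceil\sqrt w\,\rceil$. By \eqref{size} we can pick further generators $y_1,\dots,y_s,z_1,\dots,z_s\in U$ of $K(-1)^{e_n}$. Let $\mathcal M$ be a set of $w$ monomials of the form $y_jz_l$. Define $\varphi$ on $\Sym^2U$ by sending $\mathcal M$ to a basis of $W$ and all other monomials to zero. Extend $\varphi$ by Proposition \ref{closing}, and set $R=A_\varphi$.

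The algebra $R$ is standard graded, because the products $y_j*z_l$ span $W$ and $R/W=A$. Over $R$ the matrices $D_i$ form an acyclic linear complex. This is the minimal free resolution of $M=\coker D_1$, and it has the required ranks and syzygies.

\smallskip
{\bf Step 3: the Gr\"obner basis.} Write $R=P/I$, and take a lexicographic order in which the $y_j$ and $z_l$ are the smallest variables. Let $J'$ be the ideal generated by the quadratic monomials of $J$ that are not in $\mathcal M$, and let $f$ be one of these monomials. Its image in $R$ lies in $W$. So $f-g\in I$ for some $g$ in the span of $\mathcal M$. If $f$ involves only the $y_j$ and $z_l$, then $g=0$. Otherwise $f$ is larger than every monomial in $\mathcal M$. In both cases $f\in\operatorname{in}(I)$, and so $J'\subseteq\operatorname{in}(I)$.

Let $y_jz_l\in\mathcal M$ and let $\xi$ be a variable. If $\xi$ is one of $z_1,\dots,z_s$, then $z_l\xi\in J'$. Otherwise $y_j\xi\in J'$. Hence $J'$ and $J$ agree in degrees at least three, and their dimensions differ by $w$ in degree two. It follows that $P/J'$ and $R$ have the same Hilbert function. Thus $\operatorname{in}(I)=J'$, and $R$ is G-quadratic.
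\end{proof}

\begin{proof}[Proof of Theorem \ref{koszul-thm}]
Let $d$ be given by Lemma \ref{positive} for $x=u$. We have $|1+\zeta|<2$ for every root $\zeta\neq1$ of $q$. So the lemma applies to $f=(t-\frac12)u^n$ for some $n>d$. Clearing denominators, we find positive integers $w_0,p_0,\dots,p_d$ with
\[
2w_0\,tu^n\equiv w_0u^n+p_0+p_1u+\dots+p_du^d\pmod q.
\]
For an integer $L$, define $w=2Lw_0$ and
\[
\sum_{j=0}^ne_ju^j=L\,(w_0u^n+p_0+p_1u+\dots+p_du^d)+(u-1)^{m-1}.
\]
Since $(u-1)^{m-1}\equiv t^{-1}\pmod q$, the identity \eqref{identity} holds for every balanced $m$-periodic sequence $c$.

Next we choose $c$. If $m$ is odd, then $\nu(-1)=1$, so $ur=1-\nu$ for some $r\in\mathbb Z[t]$. Hence $u^nr^na-a$ is constant. If $m$ is even, then $ur=q(-1)-q$ for some $r\in\mathbb Z[t]$. Hence $u^nr^na=q(-1)^na$, where $q(-1)\neq0$. In both cases, adding a large constant to $r^na$ or to $-r^na$ gives a balanced sequence $c$ of positive integers for which $b=u^nc$ has the form $b_i=\lambda a_i+\mu$ in the statement.

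The sequence $b$ does not depend on $L$, and $e_n=w/2$. For $L\gg0$, all the $e_j$ are nonnegative and \eqref{size} holds. Now apply Proposition \ref{criterion} with $\kappa=1$.
\end{proof}

The identity \eqref{identity} can also be solved by hand. In the next two examples, a sequence of type $(m,\kappa)$ is recorded by its terms with indices $0,\dots,m-1$.

\begin{ex}\label{556}
Let $m=3$, $\kappa=1$, $n=4$ and $c=(1,0,0)$. Then
\[
uc=(1,1,0),\qquad u^3c=(2,3,3),\qquad b=u^4c=(5,5,6),
\]
while $t^{-1}c=(0,0,1)$ and $tb=(6,5,5)$. So \eqref{identity} holds for
\[
(e_0,e_1,e_2,e_3,e_4)=(4L+1,\ 2L,\ 0,\ L,\ 2L+1),\qquad w=3L+1.
\]
Here $v(b)=85$, and \eqref{size} holds for $L=1218$. We obtain a Koszul algebra $R$ with a minimal free resolution of period three,
\[
\cdots\to R(-5)^6\to R(-4)^5\to R(-3)^5\to R(-2)^6\to R(-1)^5\to R^5\to M\to0.
\]
\end{ex}

\begin{ex}\label{expo}
Let $m=5$, $\kappa=2$, $n=12$ and $c=(4,0,0,0,0)$, so that $c_{-5}=2$ and $c_{-10}=1$. Then
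\begin{gather*}
uc=(4,4,0,0,0),\qquad u^2c=(4,8,4,0,0),\\
u^3c=(4,12,12,4,0),\qquad u^5c=(6,20,40,40,20),\\
b=u^{12}c=(1654,1908,1849,1870,2420),\\
tb=(1210,1654,1908,1849,1870).
\end{gather*}
Comparing the five terms gives
\[
68\,tb=p(u)\,c,\qquad\text{where }\ p(u)=99+15u+188u^2+523u^3+1034u^5+44u^{12}.
\]
As $t^{-1}$ acts by $2(u-1)^4$, the identity \eqref{identity} holds for $\sum e_ju^j=Lp(u)+2(u-1)^4$ and $w=68L$. For $L\gg0$ the $e_j$ are nonnegative and \eqref{size} holds. We obtain a module $M$ with a linear resolution over a Koszul algebra such that, for all $i\geq0$,
\[
\beta_{5i+1}(M)=1908\cdot2^i>1849\cdot2^i=\beta_{5i+2}(M).
\]
\end{ex}

\begin{cor}\label{cx}
For every $d\in\{1,2,\dots,\infty\}$ there are a Koszul $K$-algebra and a module $M$ of complexity $d$ with a linear resolution, such that $\beta_{i+1}(M)<\beta_i(M)$ for infinitely many $i$. For finite $d$, the sequence $\beta_i(M)/i^{d-1}$ has no limit.
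\end{cor}

\begin{proof}
For $d=\infty$ use Example \ref{expo}. For finite $d$, take the $d$-th tensor powers over $K$ of the algebra and the module in Example \ref{556}. The algebra is G-quadratic, the resolution is linear, and
\[
\sum_{i\geq0}\beta_i(M)z^i=\frac{(5+5z+6z^2)^d}{(1-z^3)^d}.
\]
Let $\gamma_i>0$ be the sum of the coefficients of the numerator in the degrees congruent to $i$ modulo $3$. Then $\beta_i(M)\sim\gamma_i\,(i/3)^{d-1}/(d-1)!$. The numerator does not vanish at a primitive cube root of unity, so the $3$-periodic sequence $\gamma_i$ is not constant. Both assertions follow.
\end{proof}

\section{Gorenstein base rings}

The algebras of Section 3 have depth zero and are not Artinian. We now show that both questions have negative answers over Artinian Gorenstein rings as well. At the same time we remove the factor $\lambda$ from Theorem \ref{koszul-thm}.

\begin{thm}\label{gor-thm}
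Let $K$ be an infinite field and let $a$ be a periodic sequence of integers. The following are equivalent:
\begin{itemize}
\item[(i)] $a$ is balanced.
\item[(ii)] There are an integer $\mu$ and a finitely generated module $M$ over a Noetherian local ring with $\beta_i(M)=a_i+\mu$ for $i\gg0$.
\item[(iii)] There are an integer $\mu$, an Artinian Gorenstein local $K$-algebra, and a module $M$ over it with a periodic minimal free resolution and $\beta_i(M)=a_i+\mu$ for all $i\geq0$.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (iii) implies (ii), and (ii) implies (i) by Lemma \ref{necessary}. Assume (i). Choose an even period $m\geq4$ of $a$, take $\kappa=1$, and set $x=2-t$.

\smallskip
{\bf Step 1: a numerical identity.} The element $x$ is invertible in $\mathbb Q[t]/(q)$. It takes the value $1$ at $t=1$, and $|2-\zeta|>1$ at the other roots $\zeta$ of $q$. So for $n\gg0$, Lemma \ref{positive} applies to
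\[
f=x^{-n}\Big(t-\frac1{2m}\,(1+x+\dots+x^{m-1})\Big).
\]
Multiplying by $x^n$ and clearing denominators, we obtain integers $k\geq m$, $w_0>0$ and $p_j\geq0$ with
\begin{equation}\label{gor-identity}
w_0\,t\equiv\sum_{j=0}^{k-1}p_jx^j\pmod q,\qquad p_j>0\ \text{ for }j<m.
\end{equation}

\smallskip
{\bf Step 2: a tensor product.} Let $N'$ be a $\mathbb Z/m$-graded vector space with $\dim N'_0=2$ and $\dim N'_i=1$ for $i\neq0$. Let $Y_i$, for $i\in\mathbb Z/m$, be generic matrices of size $\dim N'_{i-1}\times\dim N'_i$. Let $G'$ be the polynomial ring on their entries modulo all quadrics. The $Y_i$ form a periodic linear complex $\mathbf G'$ over $G'$. Its homology lies in level $1$, since the entries are independent and $G'_2=0$.

A $G'$-module structure on $Q=K^2\oplus K(-1)$ is given by two specializations $Y_i^{(1)}$, $Y_i^{(2)}$ of the matrices $Y_i$ to scalar matrices. The differential of $\mathbf G'\otimes Q$ is then given by the maps
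\[
\big(Y_i^{(1)}\ \ Y_i^{(2)}\big):N'_i\oplus N'_i\longrightarrow N'_{i-1}.
\]
For general specializations these maps are surjective, and so are the corresponding maps for $(\mathbf G')^*$. Fix such a choice. Then $H_i(\mathbf G'\otimes Q)$ lies in level $0$ and has dimension $2\dim N'_i-\dim N'_{i-1}$, and likewise for the dual complex.

Let $c$ be obtained from $a$ by adding a constant so that all $c_i\geq2$. Let $C$ be a $\mathbb Z/m$-graded vector space with $\dim C_i=c_i$ and zero differential. Set
\[
G=(G')^{\otimes k},\qquad \mathbf G=C\otimes(\mathbf G')^{\otimes k},\qquad Q_j=Q^{\otimes j}\otimes K^{\otimes(k-j)}\quad(0\le j<k).
\]
The tensor product of complexes is taken in the $\mathbb Z/m$-graded sense; the usual signs are defined because $m$ is even. Thus $\mathbf G$ is a linear complex of type $(m,1)$ over $G$. Denote its differentials by $\partial_i$. Its rank sequence is $b=(1+\nu)^kc$. So $b_i=a_i+\mu\geq2$ for some integer $\mu$, and $b$ is balanced. By the K\"unneth formula, $H_i(\mathbf G)$ lies in level $k$, and
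\begin{equation}\label{gor-homology}
H_i(\mathbf G\otimes Q_j)\ \text{ lies in level $0$ and has dimension }(x^jb)_i.
\end{equation}

Let $T=G_k$, the top component of $G$. Then $H_i(\mathbf G\otimes G/T)$ lies in level $k-1$. Taking Euler characteristics, we find that its dimension is $(\gamma b)_i$, where
\[
\gamma=\sum_{j=0}^{k-1}(-1)^j(\dim G_{k-1-j})\,t^{-j}.
\]

\smallskip
{\bf Step 3: the ring.} Modulo $t^m-1$, write $\gamma=\sum_{j<m}\gamma_jx^j$ with $\gamma_j\in\mathbb Z$, and put $\gamma_j=0$ for $j\geq m$. Set $e_j=Lp_j-\gamma_j$ and $w=Lw_0$. By \eqref{gor-identity}, for $L\gg0$ we have
\[
e_j\geq0,\qquad e_0\geq v(b),\qquad w\geq\dim T+\binom{v(b)+1}{2},
\]
and
\begin{equation}\label{gor-final}
\gamma+\sum_{j=0}^{k-1}e_jx^j\equiv wt\pmod q.
\end{equation}
Let $E=\bigoplus_{j<k}Q_j(-1)^{e_j}$ and $A=G\ltimes E$. Since each $Q_j$ lives in degrees $0,\dots,k-1$, we have $TE=0$, and so $A_+T=0$. As in Proposition \ref{criterion}, fill matrices $X_1,\dots,X_m$ with distinct generators of $Q_0(-1)^{e_0}=K(-1)^{e_0}$. Let $\FF$ be the complex over $A$ with differentials $D_i=\partial_i+X_i$.

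We check the conditions of Proposition \ref{closing}. Condition (a) is clear. On $N_i\otimes A_+=N_i\otimes(G_+\oplus E)$, the differential $D_i$ agrees with $\partial_i$. In levels at least two, $\mathbf G\otimes E$ has no homology, and $\mathbf G$ has homology only in level $k$. This gives (b). In the long exact sequence of
\[
0\longrightarrow\mathbf G\otimes E\longrightarrow\FF\otimes A/T\longrightarrow\mathbf G\otimes G/T\longrightarrow0,
\]
the connecting homomorphisms go from level $k-1$ to level $k$, so they vanish. Now (c) follows from \eqref{gor-homology} and \eqref{gor-final}, because $qb=0$.

The complex $\mathbf G^*$ is isomorphic to the tensor product of the duals of the factors, and its rank sequence is balanced. Since $\gamma$ depends only on $G$, the same argument gives (b) and (c) for $\FF^*$. By Proposition \ref{closing} there is an Artinian local algebra $R=A_\varphi$ over which both the $D_i$ and their transposes form exact periodic complexes. Call them $\FF_R$ and $\FF_R^*$.

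\smallskip
{\bf Step 4: the Gorenstein property.} Let $\omega=\Hom_K(R,K)$. The complex $\FF_R\otimes_R\omega\cong\Hom_K(\FF_R^*,K)$ is exact. Hence $\FF_R$ remains exact and minimal over $R\ltimes\omega$, which is an Artinian Gorenstein local ring \cite[Theorem 3.3.6]{BH}. The cokernel of $D_1$ over this ring has Betti numbers $b_i=a_i+\mu$.
\end{proof}

We end with a remark on diagonal subalgebras and with what remains open.

\begin{rem}
A resolution as in Example \ref{556} cannot exist over a large multiple of a diagonal. Indeed, let $M$ have a linear resolution with bounded ranks over a standard graded algebra $R$. The Hilbert series satisfy
\[
H_R(z)\sum_{i\geq0}\beta_i(M)(-z)^i=H_M(z).
\]
So the sum is a rational function with bounded integer coefficients. Its poles are therefore simple and are roots of unity, and the nonreal ones are zeros of $H_R$. If $H_R$ has only real zeros, the Betti numbers have eventual period at most two, and by Lemma \ref{necessary} they are eventually constant. Brenti and Welker \cite{BW} proved that the Hilbert series of all sufficiently high Veronese subrings of a standard graded algebra have only real zeros. This applies to the $(sc,se)$-diagonal subalgebras of a standard bigraded algebra for fixed $c,e>0$ and $s\gg0$, since they are Veronese subrings of the $(c,e)$-diagonal.
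\end{rem}

Our Koszul examples are not Cohen--Macaulay, and our construction of Gorenstein examples does not preserve the grading. Moreover, all our unbounded Betti sequences tend to infinity. So the following is left open.

\begin{quest}
Is every Betti sequence over a Cohen--Macaulay Koszul algebra eventually nondecreasing? Over an arbitrary local ring, does every unbounded Betti sequence tend to infinity?
\end{quest}

\end{document}
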